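# Hedgehogs of rational maps have Hausdorff dimension 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We show that every hedgehog of a rational map, and more generally of a holomorphic map with finitely many singular values, has Hausdorff dimension 2. It even has infinite Hausdorff measure for each gauge $s^2\log\log\cdots\log(1/s)$. In the non-linearisable case its area is nevertheless zero. No condition is placed on the rotation number.*

*AMS Subject Classification: 37F50, 37F35*

## 1. Introduction.

Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be holomorphic near $0$, with $\alpha$ irrational. Either $f$ is *linearisable*, that is, holomorphically conjugate near $0$ to a rotation, or $0$ is a *Cremer point*. In both cases the fixed point lies in non-trivial invariant continua. We call $K\subset\mathbf C$ a *Siegel compactum* if $K$ is compact, connected and full, $0\in K\neq\{0\}$, $f$ is univalent on a neighbourhood of $K$, and $f(K)=K$.

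**Theorem (Pérez-Marco, [PM1]).** *If $f$ and $f^{-1}$ are univalent near the closure of a Jordan domain $D\ni0$, then $\overline D$ contains a Siegel compactum which meets $\partial D$.*

A Siegel compactum that does not lie in the closure of a linearisation domain is a *hedgehog*. For general germs, hedgehogs can be very small or very large: Biswas constructed non-linearisable ones of Hausdorff dimension 1 in [B1], and of positive area in [B2]. These germs are built for the purpose, and leave open the size of the hedgehogs of a given polynomial, rational or entire map. For the area this question is raised in [B2].

The known answers come from renormalisation. For quadratic polynomials and maps of the Inou–Shishikura class, Cheraghi, DeZotti and Yang [CDY] proved that the post-critical set has dimension 2 when $\alpha$ is of sufficiently high type and is not a Herman number. Cheraghi [Ch] proved that this set has zero area for non-Brjuno $\alpha$ of high type. Lim [L] recently obtained zero area for all neutral quadratic polynomials, using the a priori bounds of Dudko and Lyubich [DL].

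Here we determine the dimension without any restriction on the degree or on the rotation number. Following Epstein [E], a nowhere locally constant holomorphic map $f$ from an open subset of $\hat{\mathbf C}$ to $\hat{\mathbf C}$ is *of finite type* if it is a covering over the complement of a finite set $S$, whose points we call singular values. Rational maps are of finite type, and so are $\lambda(e^z-1)$, $\lambda\sin z$ and all other meromorphic functions of the Speiser class. We write $\log^*x$ for the least $k\ge0$ with $\exp^{\circ k}(1)\ge x$.

**Main Theorem.** *Let $f$ be a map of finite type with an irrationally indifferent fixed point at $0$, and let $K$ be a Siegel compactum of $f$.*

*(1) There is $A>1$ such that, for every open set $O$ meeting $K$, the set $K\cap O$ carries a probability measure $\mu$ with*
$$\mu(B(a,s))\le C_O\,s^2A^{\log^*(1/s)}\qquad(a\in\mathbf C,\ 0<s<1).$$
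*In particular $K\cap O$ has Hausdorff dimension 2, and has infinite Hausdorff measure for the gauge $s^2\log^{\circ k}(1/s)$, for every $k\geq 1$.*

*(2) If $f$ is not linearisable, then $K$ has zero area.*

Thus neither the examples of [B1] nor those of [B2] can occur for a map of finite type. The theorem applies to arbitrarily small hedgehogs. In the linearisable case, it applies to the part of a hedgehog outside the closed Siegel disk. It also extends the Cremer case of [CDY] to all rational maps and all rotation numbers:

**Corollary.** *If a rational map has a Cremer cycle, then the intersection of its post-critical set with its Julia set has Hausdorff dimension 2.*

## 2. The proof.

### 2.1 General idea of the proof.

Let $q_n$ be the denominators of the convergents of $\alpha$. We regard the displacement
$$v_n=f^{q_n}-\mathrm{id}$$
as a holomorphic vector field, and put $\delta_n=|v_n|$.

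In section 2.2, which holds for all germs, we construct closed Jordan domains $\Omega_n$ shrinking to $K$. The set $K$ is $O(\delta_n)$-dense in $\Omega_n$, and $\Omega_n$ is invariant under the flow of $v_n$ for a whole sector of complex times. The boundaries are Pérez-Marco's quasi-invariant curves. The method of passing estimates from these curves to $K$ by the maximum principle is also his ([PM2], [PM3], [PM4]).

The sector of times makes $\Omega_{n+1}$ thick at the scale $\delta_n$, unless $v_{n+1}$ varies wildly at that scale. The main new ingredient, proved in section 2.3, excludes this. It is a doubling inequality, which uses only that $f^q$ has $O(q)$ singular values. It may be seen as a quantitative form of Fatou's bound on the number of cycles of parabolic petals.

In section 2.4 we deduce that a disc in $\Omega_n$ either survives almost entirely in $\Omega_{n+1}$, or keeps a definite fraction of its area while the scale $\delta_n$ drops exponentially. Losses of area are therefore extremely rare, and this produces the function $\log^*$.

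The letters $C,c$ denote positive absolute constants. Statements for "large $n$" and the symbols $o(1)$ are uniform in the points and iterates concerned, but may depend on $f$, $K$ and on parameters fixed beforehand.

### 2.2 The domains $\Omega_n$.

In this section $K$ is a Siegel compactum of an arbitrary germ.

**2.2.1) The external circle map.**

Let $\psi:\mathbf H\to\mathbf C-K$ be the composition of $Z\mapsto e^{-2\pi iZ}$ with the exterior Riemann map of $K$. It is injective modulo $\mathbf Z$. By [PM1, Theorem 2], we have $f\circ\psi=\psi\circ g$ near $\mathbf R$, where $g$ is the lift of an analytic circle diffeomorphism with rotation number $\pm\alpha$ modulo 1. Fix a strip around $\mathbf R$ on which $g'\ne0$ and the Schwarzian derivative $Sg$ is bounded.

We index the convergents $p_n/q_n$ by the rotation number of $g$, so that $q_{n+2}=a_{n+2}q_{n+1}+q_n$. For $x\in\mathbf R$ put
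$$x_j=g^j(x),\qquad g_n=g^{q_n}-p_n,\qquad g_n(x)-x=\sigma_n\ell_n(x),$$
where $\sigma_n=(-1)^n$ and $\ell_n>0$. We use three classical facts. The first two follow from Denjoy's theorem; for the third see [Y, Corollary 3.20].

**(R1)** $\max\ell_n\to0$, and $\sum_{0\le j<q_{n+1}}\ell_n(x_j)\le1$.

**(R2)** For $0<k<q_{n+1}$, no point of $x_k+\mathbf Z$ lies strictly between $g_n^{-1}(x)$ and $g_n(x)$.

**(R3)** $g_n'\to1$ uniformly. Hence $\ell_n(x')=(1+o(1))\ell_n(x)$ when $x'-x=O(\ell_n(x))$.

The following is a form of the Denjoy–Yoccoz lemma ([Y], [PM2]).

**Lemma 2.1.** *Fix $R\ge2$. For large $n$, all $x\in\mathbf R$ and $0\le j\le2q_{n+1}$, the formula*
$$g^j(x+\ell_n(x)\zeta)=x_j+\ell_n(x_j)G_j(\zeta)$$
*defines $G_j$ on $\{|\zeta|\le R\}$, and $G_j=\mathrm{id}+o(1)$ in the $C^1$ norm there.*

**Proof.** Suppose that $|G_l'-1|\le1/2$ for all $l<j$. Then the corresponding iterates stay in the strip, so $G_j$ is defined. By the chain rule and (R1),
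$$|SG_j|\le\tfrac94\sup|Sg|\sum_{l<j}\ell_n(x_l)^2\le\tfrac92\sup|Sg|\cdot\max\ell_n=o(1).$$
The equation $y''+\frac12(SG_j)y=0$ therefore has solutions $y_1=\zeta+o(1)$ and $y_2=1+o(1)$ in $C^1$ on the closed disc, and $G_j=M\circ(y_1/y_2)$ for a Möbius map $M$.

Now $G_j$ fixes $0$ and $\sigma_n$. Since $g^j$ commutes with $g_n^{-1}$, (R3) shows that $G_j$ sends some point $-\sigma_n+o(1)$ to a point $-\sigma_n+o(1)$. Thus $M=\mathrm{id}+o(1)$. The errors do not depend on $j$, so the induction continues. $\diamondsuit$

**2.2.2) The vector fields $v_n$.**

For $Y>0$, let $U_{n,Y}$ be the closed Jordan domain bounded by
$$\gamma(x)=\psi(x+iY\ell_n(x)).$$
It contains $K$. For fixed $Y$, it lies in any given neighbourhood of $K$ once $n$ is large.

**Proposition 2.2.** *There are absolute constants $C_0$, $C_1$ and $Y_0\ge2C_0$ such that, for each fixed $Y\ge Y_0$ and all large $n$, the following hold with $U=U_{n,Y}$.*

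*(a) The maps $f^j$, $0\le j\le2q_{n+1}$, are univalent near $U$, and $|v_n'|,|v_{n+1}'|\le C_0/Y$ on $U$.*

*(b) $B(z,Y\delta_n(z)/C_0)\subset U$ for every $z\in K$.*

*(c) The only zero of $v_n$ in $U$ is a simple zero at $0$. For $0<k<q_{n+1}$ we have $|f^k-\mathrm{id}|\ge\delta_n/10$ on $U$.*

*(d) On every disc in $U-\{0\}$, the primitives of $1/v_n$ are univalent.*

*(e) We have $\delta_{n+1}\le1.1\,\delta_n$ on $U$, and $\delta_m\le0.6\,\delta_n$ on $U$ for at least one $m\in\{n+1,n+2\}$.*

*Moreover, the domains $\Omega_n=U_{n,Y_0}$ satisfy, for large $n$:*

*(f) $\mathrm{dist}(z,K)\le C_1\delta_n(z)$ for every $z\in\Omega_n$.*

*(g) Let $\Sigma_n=\{-i\sigma_nre^{i\theta}:r\ge0,\ |\theta|\le\pi/4\}$, and let $Z(t)$ solve $Z'=v_n(Z)$ on a disc centred at $t=0$. If $Z(0)\in\Omega_n$, then $Z(t)\in\Omega_n$ for $t\in\Sigma_n$. If $Z(0)\notin\Omega_n$, then $Z(t)\notin\Omega_n$ for $t\in-\Sigma_n$.*

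**Proof.** Apply Lemma 2.1 with $R=Y+2$. The maps $G_j$ are real, so they send the upper half-disc into $\mathbf H$. Hence the first $2q_{n+1}$ iterates of a neighbourhood of $U$ remain close to $K$, where $f$ is univalent.

Fix $x$ and put $\varphi(\zeta)=\psi(x+\ell_n(x)\zeta)$. This map is univalent on $B(iY,Y)$. Let $m\in\{n,n+1,n+2\}$ satisfy $q_m\le2q_{n+1}$, and put $b_m=(g_m(x)-x)/\ell_n(x)$. Then $b_n=\sigma_n$. Also $|b_m|\le1+o(1)$, because $g_m(x)$ lies between $g_n^{-1}(x)$ and $g_n(x)$.

By Lemma 2.1 and (R3), in the coordinate $\zeta$ the map $f^{q_m}$ is $\zeta\mapsto\zeta+b_m+o(1)$, in the $C^1$ sense. Koebe's theorems give, with absolute implied constants,
$$v_m(\gamma(x))=\varphi'(iY)\big(b_m+O(1/Y)\big),\qquad v_m'(\gamma(x))=O(1/Y),\tag{1}$$
$$\mathrm{dist}(\gamma(x),K)\ge\tfrac14Y|\varphi'(iY)|.\tag{2}$$
By (R3) we also have
$$\ell_n(x)\gamma'(x)=(1+o(1))\varphi'(iY).\tag{3}$$
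We take $Y_0$ large compared with the implied constants.

(a) The bounds follow from (1) and the maximum principle.

(b) Let $z'\in\partial U$ be nearest to $z$, and let $D=|z-z'|$. By (1) and (2), $\delta_n(z')\le8D/Y$. Integrating $v_n'$ along $[z',z]$ gives $\delta_n(z)\le CD/Y$.

(c) We have $f^k(\gamma(x))=\psi(x_k+\ell_n(x_k)\zeta_k)$ with $\zeta_k=iY+o(1)$. Suppose this point lay in $\varphi(B(iY,1/2))$. Comparing imaginary parts in $\mathbf H$ would give $\ell_n(x_k)\le2\ell_n(x)$. Comparing real parts would then give $\mathrm{dist}(x,x_k+\mathbf Z)\le(\frac12+o(1))\ell_n(x)$, contrary to (R2) and (R3). By the one-quarter theorem,
$$|f^k(\gamma(x))-\gamma(x)|\ge|\varphi'(iY)|/8\ge\delta_n(\gamma(x))/10 .$$

The same argument applies as $\zeta_k$ is moved linearly to $iY$. So $f^k|_{\partial U}$ is homotopic, through maps without fixed points, to the self-map $\gamma(x)\mapsto\gamma(x_k)$ of $\partial U$. The displacement of a fixed-point-free self-map of a Jordan curve has winding number 1. Hence $f^k-\mathrm{id}$ has exactly one zero in $U$, counted with multiplicity, namely $0$. This applies in particular to $k=q_n$. The maximum principle for $v_n/(f^k-\mathrm{id})$ gives the inequality.

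(d) Let $\tau=\oint_{\partial U}dz/v_n=2\pi i/v_n'(0)$. By (1) and (3), the argument of $dz/v_n$ along $\partial U$ stays within $\pi/8$ of a constant. Hence $\mathrm{Re}\,(dz/(\tau v_n))>0$ along $\partial U$. The function
$$E=\exp\Big(\frac{2\pi i}{\tau}\int\frac{dz}{v_n}\Big)$$
is single-valued and holomorphic on $U$, and its argument increases strictly by $2\pi$ along $\partial U$. So $E$ is injective on $\partial U$, and therefore on $U$. This implies (d).

(e) Take $m=n+1$ if $a_{n+2}\ge2$, and $m=n+2$ otherwise. In both cases $q_m\le2q_{n+1}$, and the conjugacy to a rotation shows that $g_m^2(x)$ lies between $g_n^{-1}(x)$ and $g_n(x)$. By (R3), $|b_m|\le\frac12+o(1)$. Now apply (1) and the maximum principle to $v_{n+1}/v_n$ and to $v_m/v_n$.

(f) A point of $\Omega_n-K$ has the form $z=\varphi(iy)$ with $0<y\le Y_0$, and $f^{q_n}(z)=\varphi(iy+\sigma_n+o(1))$. The hyperbolic distance in $\mathbf C-K\cong\mathbf H/\mathbf Z$ between these two points is bounded below in terms of $Y_0$. By the Schwarz lemma, this distance tends to $0$ with $\delta_n(z)/\mathrm{dist}(z,K)$.

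(g) By (1) and (3), for $t\in\Sigma_n-\{0\}$ the field $tv_n$ points strictly into $\Omega_n$ along the boundary. This gives the first assertion, and the second follows by reversing time. $\diamondsuit$

**2.2.3) Estimates near $K$.**

From (e) we get, for large $n$ and $m\ge n$,
$$\delta_m\le2(5/6)^{m-n}\delta_n\quad\text{on }\Omega_n\cap\dots\cap\Omega_m.\tag{4}$$
In particular there is a constant $C_K$ with
$$\delta_n(z)\le C_K(5/6)^n|z|\qquad(z\in K).\tag{5}$$

**Lemma 2.3.** *Fix $R>0$. Let $z\in K-\{0\}$ and $w\in B(z,R\delta_n(z))$, and write $z_j=f^j(z)$, $w_j=f^j(w)$. As $n\to\infty$:*

*(i) $v_n(w)=(1+o(1))v_n(z)$ and $v_{n+1}'(w)=o(1)$;*

*(ii) $(f^j)'(w)=(1+o(1))\,v_n(z_j)/v_n(z)$ for $0\le j\le q_{n+1}$;*

*(iii) the discs $B(w_j,\delta_n(z_j)/40)$, $0\le j<q_{n+1}$, are pairwise disjoint for large $n$.*

**Proof.** Use (a) and (b) with $Y$ arbitrarily large. They give (i) directly. With Koebe's theorem they give $(f^j)'=(1+o(1))(f^j)'(z)$ on $B(z,(R+1)\delta_n(z))$. Since $v_n(z_j)=f^j(z+v_n(z))-f^j(z)$, part (ii) follows.

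By (ii), $|w_j-z_j|\le2R\delta_n(z_j)$. Suppose that the discs with indices $i<j$ meet. Applying (i) at whichever of $z_i,z_j$ has the larger $\delta_n$, we get $\delta_n(z_j)=(1+o(1))\delta_n(z_i)$. Hence $|w_j-w_i|\le\delta_n(z_i)/19$. But $w_i\in U_{n,Y}$ for a fixed $Y$ depending on $R$, so (c) gives $|w_j-w_i|\ge\delta_n(w_i)/10\ge\delta_n(z_i)/11$. $\diamondsuit$

The next lemma also follows from the unique ergodicity theorem of [PM4]. We include a direct proof.

**Lemma 2.4.** *If some forward orbit in $K$ stays away from $0$, then $f$ is linearisable.*

**Proof.** Suppose $z\in K$ and $|f^k(z)|\ge\rho>0$ for all $k\ge0$. Fix a large $n$. By (b) and (5), the infinite polygonal path $\Gamma$ through $z,f^{q_n}(z),f^{2q_n}(z),\dots$ lies in $\Omega_n-B(0,\rho/2)$. By Lemma 2.3(i), each side contributes a number within $1/2$ of $1$ to $\int d\zeta/v_n$. The function $1/v_n(\zeta)-1/(v_n'(0)\zeta)$ has a bounded primitive on $\Omega_n$. Hence $\int d\zeta/\zeta$ is unbounded along $\Gamma$.

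If some point of $B(0,\rho/2)$ were outside $\Omega_n$, we could join $0$ to $\infty$ by a simple polygonal path with finitely many sides that avoids $\Gamma$. On its complement there would be a branch of the logarithm bounded on $\Gamma$, which is impossible.

So $B(0,\rho/2)$ lies in $\Omega_n$ for all large $n$, and hence in $K$. The iterates of $f$ are then bounded near $0$, so $f$ is linearisable. $\diamondsuit$

### 2.3 A doubling inequality.

This section involves no dynamics.

**Proposition 2.5.** *There is an absolute constant $b_0>0$, and for each $\nu\geq 1$ a constant $A_\nu$, with the following property. Let $F$ be a map of finite type with at most $\nu q$ singular values, and put $v=F-\mathrm{id}$. Let $B(z_j,r_j)$, $1\le j\le q$, be disjoint discs on which $F$ is defined and finite. Suppose that $a>0$, $0<b\le b_0$, and that for every $j$*
$$\max_{|z-z_j|\le r_j/8}|v|\le ar_j,\qquad\max_{|z-z_j|\le r_j/2}|v|\ge br_j .$$
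*Then $b\le A_\nu a$.*

Let $S$ be the set of singular values of $F$, and put
$$P=S\cup\{F(\infty)\}\cup\{z_1,\dots,z_q\},\qquad\hat P=P\cup F(P)\cup\{0,1\},$$
where infinite or undefined values are discarded. Let $d(z)=\mathrm{dist}(z,P)$, and let $\rho$ be the hyperbolic density of $\mathbf C-\hat P$. We have $\#P\le(\nu+2)q$, and by Gauss–Bonnet
$$\int_{\mathbf C}\rho^2=2\pi(\#\hat P-1)\le C\nu q.\tag{6}$$

For a small absolute constant $\varepsilon>0$, let $X$ be the open set of points $z\in\mathbf C-P$ where $F$ is defined and $|v(z)|<\varepsilon d(z)$. Let $X^*$ be the union of those components of $X$ which are not contained in any Euclidean disc disjoint from $P$.

**Lemma 2.6.** *If $\varepsilon$ is small enough, then $F$ is defined and finite on $B(z,d(z)/2)$ for every $z\in X^*$, and*
$$\big|\nabla(|v|/d)\big|\le C\rho\quad\text{almost everywhere on }X^*.$$

**Proof.** By an affine change of coordinate, assume that $z=1$ and that $0$ is a point of $P$ nearest to $z$. The disc $D=B(1,1)$ is disjoint from $P$. So $X$ contains a path $\beta$ in $\overline{B}(1,1/2)$ from $1$ to the boundary of that smaller disc.

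Along $\beta$ we have $|v|<2\varepsilon$. Thus $F(\beta)$ is a continuum in $B(1,3/4)$ of diameter at least $1/4$. Since $D$ contains neither a singular value nor $F(\infty)$, there is a univalent inverse branch $h:D\to\mathbf C$ with $h\circ F=\mathrm{id}$ on $\beta$. We have $|h-\mathrm{id}|<2\varepsilon$ on $F(\beta)$.

By Koebe's theorem such maps $h$ form a normal family. Any limit as $\varepsilon\to0$ is the identity on a non-degenerate continuum, and hence on $D$. So for small $\varepsilon$ the map $h$ is as close to the identity as we wish on compact subsets of $D$. In particular $F=h^{-1}$ on $B(1,1/2)$, and $|F'(1)-1|\le1/2$.

Almost every point has a unique nearest point in $P$. In that case $|v(\zeta)|/d(\zeta)=|F(\zeta)/\zeta-1|$ near $\zeta=1$, so it suffices to prove $|F'(1)-F(1)|\le C\rho(1)$. Put
$$L=\min\{\max(|p|,1/|p|):p\in\hat P,\ p\ne0\}.$$
The classical lower bound for the hyperbolic metric of $\mathbf C-\{0,p\}$ (see [BP]) gives $\rho(1)\ge c/(1+\log L)$. It remains to show that
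$$|F'(1)-F(1)|\le\frac{C}{1+\log L}.\tag{7}$$
We may assume $\log L\ge100$.

The annulus $\mathcal A=\{1/L<|w|<L\}$ is disjoint from $\hat P$. So the germ of $h$ at $1$ continues along every path in $\mathcal A$, and the continuations omit $0$ and $\infty$. Continue it once around the unit circle, along a fixed chain of discs of radius $1/2$. On each disc the continuation is univalent. By normality and the identity theorem, applied successively along the chain, it tends to the identity as $\varepsilon\to0$.

For small $\varepsilon$, the initial and final branches on $B(1,1/2)$ thus have overlapping images. Being inverse branches of $F$, they coincide. Hence $h$ is single-valued and univalent on $\mathcal A$, and the image of the unit circle winds once around $0$.

It follows that $\tilde h(\zeta)=\log h(e^\zeta)$ is univalent on the strip $|\mathrm{Re}\,\zeta|<\log L$ and commutes with translation by $2\pi i$. Let $\zeta_0=\log F(1)$, which is close to $0$. By Koebe's theorem, $\tilde h'/\tilde h'(\zeta_0)=1+O(1/\log L)$ on the segment $[\zeta_0,\zeta_0+2\pi i]$. The mean of $\tilde h'$ over this segment is $1$. Therefore
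$$F'(1)/F(1)=1/\tilde h'(\zeta_0)=1+O(1/\log L),$$
which is (7). $\diamondsuit$

**Proof of Proposition 2.5.** The function
$$u=\log\frac{|v|}{d}=\max_{p\in P}\log\Big|\frac{v(z)}{z-p}\Big|$$
is subharmonic on $X^*$. By Lemma 2.6, $F$ is holomorphic near each point of $\partial X^*$ in $\mathbf C-P$, and so $u=\log\varepsilon$ at such points. Put $t_*=\log\varepsilon-2$ and $b_0=e^{t_*}$. For $t_1<t_2\le t_*$ we estimate
$$I=\int_{X^*\cap\{t_1<u<t_2\}}|\nabla u|^2$$
from above and from below.

*Upper bound.* Let $\chi$ be the piecewise linear function which rises from $0$ to $1$ on $[t_1,t_2]$, equals $1$ on $[t_2,t_*]$, falls to $0$ on $[t_*,t_*+1]$, and vanishes elsewhere. Finite sets have zero capacity, so there are smooth functions $0\le\eta_k\le1$, compactly supported in $\mathbf C-P$, with $\eta_k\to1$ and $\int|\nabla\eta_k|^2\to0$.

The function $\chi(u)\eta_k$ on $X^*$ is non-negative, Lipschitz and compactly supported. By subharmonicity,
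$$\int_{X^*}\nabla u\cdot\nabla(\chi(u)\eta_k)\le0 .$$
Lemma 2.6 gives $|\nabla u|\le Ce^{-u}\rho$, so $\nabla u$ is square integrable on $X^*\cap\{u\ge t_1\}$. Letting $k\to\infty$, we obtain $\int_{X^*}\chi'(u)|\nabla u|^2\le0$. By (6), this yields
$$\frac{I}{t_2-t_1}\le\int_{X^*\cap\{t_*<u<t_*+1\}}|\nabla u|^2\le C\nu q.\tag{8}$$

*Lower bound.* At least half of the discs $B(z_j,r_j)$ contain at most $2(\nu+2)$ points of $P$. Normalise one of these to be the unit disc; this changes neither $u$ nor its Dirichlet integral. Some circle $|z|=s$, with $1/16\le s\le1/8$, lies at distance at least $c_\nu>0$ from $P$. Take
$$t_1=\log(a/c_\nu),\qquad t_2=\log(b/2).$$
We may assume $t_1<t_2$, since otherwise $b\le2a/c_\nu$.

Let $\tilde u=\max(t_1,\min(u,t_2))$ on $X^*$, and $\tilde u=t_2$ elsewhere. This function is locally Lipschitz on $\mathbf C-P$, and its total Dirichlet integral is $I$.

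On the circle $|z|=s$ we have $u\le t_1$. This circle surrounds $0\in P$, so it lies in $X^*$, and $\tilde u=t_1$ on it. By the maximum principle, every circle $|z|=r$ with $1/2\le r\le3/4$ contains a point where $|v|\ge b$. Since $d\le1$, we have $\tilde u=t_2$ at that point, provided the circle avoids $P$.

Let $I_j$ be the Dirichlet integral of $\tilde u$ over our disc. By Cauchy–Schwarz, some such circle $|z|=r$ has $\mathrm{osc}\,\tilde u\le C\sqrt{I_j}$. By integration along radii, the mean of $\tilde u$ on it differs from $t_1$ by at most $C\sqrt{I_j}$. Thus $I_j\ge c(t_2-t_1)^2$.

Summing over these discs gives $I\ge cq(t_2-t_1)^2$. With (8) we get $t_2-t_1\le C\nu$, which proves the proposition. $\diamondsuit$

### 2.4 From $\Omega_n$ to $\Omega_{n+1}$.

From now on $f$ is of finite type, with a set $S$ of at most $\nu$ singular values. Then $f^q$ is a covering over the complement of $S\cup f(S)\cup\dots\cup f^{q-1}(S)$, so it has at most $\nu q$ singular values.

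**Proposition 2.7.** *Let $n\to\infty$ along a sequence, and let $z\in K-\{0\}$ vary along it. Divide the function*
$$\zeta\mapsto v_{n+1}(z+\delta_n(z)\zeta)$$
*by its maximum modulus on the closed unit disc. Then a subsequence converges locally uniformly to an entire function $W\not\equiv0$.*

**Proof.** Write $\delta=\delta_n(z)$ and fix $T>1$. It suffices to bound the normalised functions on $B(0,T)$. By Lemma 2.3(i), $v_{n+1}=v_{n+1}(z)+o(\delta)$ on $B(z,(T+1)\delta)$. This settles the case $\delta_{n+1}(z)\ge b_0\delta/40$. Otherwise $\delta_{n+1}\le b_0\delta/20$ on that disc.

Fix $w\in B(z,T\delta)$. We apply Proposition 2.5 to $F=f^{q_{n+1}}$ and to the $q_{n+1}$ disjoint discs $B(w_j,r_j)$ of Lemma 2.3(iii), where $r_j=\delta_n(z_j)/40$. By (a) and (b), $F$ is holomorphic on them.

Since $F$ commutes with $f^j$, Lemma 2.3(ii) gives, for $w'\in B(w,r_0)$,
$$|v_{n+1}(f^j(w'))|=|f^j(F(w'))-f^j(w')|=(1+o(1))\frac{r_j}{r_0}|v_{n+1}(w')| .$$
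It also gives
$$\overline B(w_j,r_j/8)\subset f^j(B(w,r_0/6)),\qquad f^j(\overline B(w,r_0/3))\subset B(w_j,r_j/2).$$

Put $m(t)=r_0^{-1}\sup_{B(w,tr_0)}\delta_{n+1}$. The hypotheses of Proposition 2.5 then hold with $a=2m(1/6)$ and $b=m(1/3)/2\le b_0$. Hence
$$\sup_{B(w,\delta/120)}\delta_{n+1}\le4A_\nu\sup_{B(w,\delta/240)}\delta_{n+1}\qquad\text{for all }w\in B(z,T\delta).$$
Applying this at most $240T$ times bounds the supremum on $B(z,T\delta)$ by a fixed multiple of the supremum on $B(z,\delta)$. $\diamondsuit$

We call $W$ a *limit field*. The normalised functions are positive multiples of the field $v_{n+1}$ written in the coordinate $\zeta$, so (g) applies to their flows.

**Lemma 2.8.** *For each $R>0$ there is $\kappa>0$ such that the following holds for large $n$. If $z\in K-\{0\}$ and $w\in B(z,R\delta_n(z))$, then $B(w,\delta_n(z))$ contains a disc of radius $\kappa\delta_n(z)$ which lies in $\Omega_{n+1}$ if $w\in\Omega_{n+1}$, and is disjoint from $\Omega_{n+1}$ if $w\notin\Omega_{n+1}$.*

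**Proof.** Otherwise take a sequence of counterexamples with $n\to\infty$ and $\kappa\to0$, and work in the coordinate $\zeta$. Passing to a subsequence, we may assume that there is a limit field $W$, that $w\to w_\infty$, that $\Sigma_{n+1}=\Sigma$ is constant, and that the same one of the two cases always occurs.

Let $\mathcal X$ be $\Omega_{n+1}$ or its complement, whichever contains $w$. It is connected, and its rescaled diameter tends to infinity. Choose $s\in(1/4,1/2)$ such that $W$ has no zero on $|\zeta-w_\infty|=s$, and choose a point of $\mathcal X$ on $|\zeta-w|=s$.

Along a subsequence, the flows of the normalised fields starting at these points converge on a small disc $|t|<t_0$ to a univalent map with image in $B(w_\infty,3/4)$. By (g), they send the part of this disc lying in $\Sigma$, respectively in $-\Sigma$, into $\mathcal X$. These images contain discs of radius bounded below, a contradiction. $\diamondsuit$

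A *disc of level $n$* is a disc $B=B(x,r)\subset\Omega_n-\{0\}$. Its *height* is $r/\delta_n(x)$. By (d), Koebe's estimates for derivatives apply to $1/v_n$ on $B$.

**Lemma 2.9.** *Let $B=B(x,r)$ have level $n$ and height $H$, both sufficiently large. Then at least one of the following holds:*

*(I) $B(x,(1-H^{-1/4})r)\subset\Omega_{n+1}$;*

*(II) $\delta_{n+1}\le\exp(-H^{1/5})\,\delta_n$ on $B(x,r/2)$.*

**Proof.** Suppose both fail along a sequence with $n\to\infty$ and $H\to\infty$. Put $t=H^{-1/4}$, and take $w\in B(x,(1-t)r)$ outside $\Omega_{n+1}$. Koebe's theorem gives $\delta_n(w)\le8\delta_n(x)/t=8t^3r$.

By (f) there is $z\in K$ with $|z-w|\le C_1\delta_n(w)=o(tr)$. Put $\delta=\delta_n(z)$. Koebe's theorem on $B(w,tr)$ gives $\delta=(1+o(1))\delta_n(w)$. Thus
$$\delta\le16t^3r,\qquad|z-w|\le2C_1\delta,\qquad B(z,tr/2)\subset B(x,(1-t/4)r).$$
Pass to a subsequence with a limit field $W$ at $z$, with $\Sigma_{n+1}=\Sigma$ constant, and with $w\to w_\infty$ in the coordinate $\zeta$.

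*Step 1: $W$ is not constant.* Suppose it is. Then the flows converge to translations. By (f), the rescaled set $K$ comes within $2C_1$ of any given point, for large $n$. So, along a subsequence, we can choose points of $K$ converging to some $\zeta_\infty$ such that $w_\infty$ is interior to the sector $\zeta_\infty+W\Sigma$. By (g), $w\in\Omega_{n+1}$ for large $n$, a contradiction.

Put $Q=v_{n+1}/v_n$ and $M=\sup_{B(z,\delta)}|Q|$. By Step 1 and Lemma 2.3(i), there are fixed $s\in(0,1/4)$ and $\eta>0$ such that
$$|Q-Q(z)|\ge\eta M\quad\text{on }\partial B(z,s\delta).\tag{9}$$

*Step 2: $Q$ takes the value $Q(z)$ many times.* Let $N=\lfloor t^{-19/10}\rfloor$, so that $N\delta=o(tr)$. On $D=B(z,4N\delta)$, Koebe's theorem gives
$$v_n=(1+o(1))v_n(z),\qquad|v_n'|\le C\delta/(tr)=o(1/N).$$
Let $F=f^{q_n}$. For $0\le k\le N$, the map $F^k$ therefore sends $B(z,3\delta)$ into $D$, with derivative $1+o(1)$. Each step displaces points by $(1+o(1))v_n(z)$, so the sets $F^k(B(z,s\delta))$ are pairwise disjoint.

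Since $F$ commutes with $f^{q_{n+1}}$, for $z'\in B(z,\delta)$ we have
$$v_{n+1}(F^k(z'))=F^k(z'+v_{n+1}(z'))-F^k(z')=(1+o(1))v_{n+1}(z').$$
Here (e) ensures that $z'+v_{n+1}(z')\in B(z,3\delta)$. Hence $Q\circ F^k=Q+o(M)$ on $B(z,\delta)$. By (9) and Rouché's theorem, $Q-Q(z)$ vanishes in each set $F^k(B(z,s\delta))$. So it has at least $N$ zeros in $D$.

*Step 3: $Q$ is exponentially small.* By (e), $|Q-Q(z)|\le3$ on $B$. Dividing by the Blaschke product of the $N$ zeros in the disc $B(z,tr/2)$ gives $|Q-Q(z)|\le3\cdot2^{-N}$ on $B(z,\delta)$. By (9), $|Q(z)|\le M\le3\cdot2^{-N}/\eta$.

Now use the Blaschke product of the same zeros in $B$. They lie in $B(x,(1-t/4)r)$, so each factor has modulus at most $e^{-t/24}$ on $B(x,r/2)$. On that disc,
$$|Q|\le3e^{-tN/24}+3\cdot2^{-N}/\eta .$$
Since $tN\sim H^{9/40}$ and $9/40>1/5$, this gives (II), a contradiction. $\diamondsuit$

**Lemma 2.10.** *There is $\theta\in(0,1)$ with the following property. Let $B=B(x,r)$ have level $n$ and height $H$, both sufficiently large, and suppose that $K$ has no interior point in $B$. Then there are finitely many discs, with disjoint closures contained in $B$, such that*

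- *each has level greater than $n$, height at least $\exp(H^{1/6})$, and diameter at most $Cr/H$;*
- *their total area is at least $\theta\,\mathrm{area}(B)$.*

**Proof.** Put $r_n=r$. Given a disc $B(x,r_m)$ of level $m$ and height $H_m$ which satisfies (I), put $r_{m+1}=(1-H_m^{-1/4})r_m$ and continue. If $H$ is large, induction and (4) give
$$r_m\ge r/2,\qquad H_m\ge\tfrac14(6/5)^{m-n}H,$$
because these lower bounds make $\sum H_m^{-1/4}\le1/2$.

If the process never stopped, $B(x,r/2)$ would lie in all the $\Omega_m$, $m\geq n$, and hence in $K$. So (II) holds at some level $m\ge n$.

Put $\delta=\delta_m(x)=r_m/H_m$. On $B(x,r_m/2)$ the function $\delta_m$ is comparable to $\delta$, with absolute constants. By (f), this disc contains at least $cH_m^2$ pairwise disjoint closed discs of the form $\overline B(z,\delta_m(z))$ with $z\in K$.

Lemma 2.8, with $R=1$ and $w=z$, provides in each of them a disc of level $m+1$ and radius $\kappa\delta_m(z)$. These discs have total area at least $c\kappa^2r_m^2$, and diameters at most $C\delta\le4Cr/H$. By (II), their heights are at least $c\kappa\exp(H_m^{1/5})\ge\exp(H^{1/6})$. $\diamondsuit$

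### 2.5 Dimension and area.

**Proof of Main Theorem, part (1).** We use McMullen's scheme of nested sets [Mc]. If $K\cap O$ has an interior point, normalised area on a small disc will do. Assume that it has none.

Take $z\in K\cap O$ with $z\ne0$. By Lemma 2.3(i), $v_n$ is asymptotically constant on $B(z,R\delta_n(z))$ for every fixed $R$. By (g) and (5), $O$ therefore contains discs of arbitrarily large level and height. Fix such a disc $B_0$, of radius less than $1$ and of large height $h_0$.

Applying Lemma 2.10 repeatedly, we obtain nested generations of discs, with $B_0$ as generation $0$. The discs of generation $k$ have heights at least $h_k$, where $h_{k+1}=\exp(h_k^{1/6})$. The numbers $T_k=h_k^{1/12}$ satisfy
$$T_{k+1}=\exp(T_k^2/12)\ge\exp(T_k).$$
So the discs of generation $k+1$ have diameters at most
$$C/h_k\le1/T_k\le1/\exp^{\circ k}(1).\tag{10}$$

Give $B_0$ mass $1$, and share the mass of each disc among its children in proportion to area. Let $\mu_k$ be the measure which spreads these masses uniformly over the discs of generation $k$. Its density is at most $\theta^{-k}/\mathrm{area}(B_0)$.

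The $\mu_k$ converge to a probability measure $\mu$ which gives each closed disc its assigned mass. The levels tend to infinity, so $\mu$ is supported on $K\cap O$.

Given $0<s<1$, take $k=\log^*(1/s)+1$. By (10), every closed disc of generation $k$ which meets $B(a,s)$ lies in $B(a,2s)$. Hence
$$\mu(B(a,s))\le\mu_k(B(a,2s))\le\frac{4\pi s^2}{\mathrm{area}(B_0)}\,\theta^{-\log^*(1/s)-1}.$$
This is the required bound, with $A=1/\theta$. For each fixed $j$ we have $A^{\log^*(1/s)}=o(\log^{\circ j}(1/s))$ as $s\to0$. The remaining assertions follow from the mass distribution principle. $\diamondsuit$

**Proof of Main Theorem, part (2).** As in [Ch] and [L], we rule out points of density. Suppose that $z\in K-\{0\}$ is a Lebesgue density point of $K$. By Lemma 2.8 and (5), for every fixed $R$ and all large $n$,
$$B(z,R\delta_n(z))\subset\Omega_{n+1}-\{0\}.\tag{11}$$
Since $R$ is arbitrary, (d) and Koebe's theorem give
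$$v_{n+1}=(1+o(1))v_{n+1}(z)\quad\text{on }B(z,10\delta_n(z)).\tag{12}$$
We show that the orbit of $z$ stays away from $0$. By Lemma 2.4, $f$ is then linearisable.

Put $G=f^{q_{n+1}}$, $a=a_{n+2}$, $z'=G^a(z)$ and $y=f^{q_{n+2}}(z)=f^{q_n}(z')$. By (e), $|y-z|\le\delta_n(z)$, and $|y-z'|=\delta_n(z')$. Lemma 2.3(i), applied at $z$ and at $z'$, shows that $\delta_n(z')=(1+o(1))\delta_n(z)$. Thus $|z'-z|\le3\delta_n(z)$.

By (b), (5) and (11), the closed polygon with vertices $z,G(z),\dots,G^a(z)$ lies in $\Omega_{n+1}-\{0\}$. The integral of $d\zeta/v_{n+1}$ around it is therefore an integer multiple of $2\pi i/v_{n+1}'(0)$, and
$$\frac{2\pi}{|v_{n+1}'(0)|}=\frac{2\pi}{|e^{2\pi iq_{n+1}\alpha}-1|}\ge q_{n+2}\ge3a .$$

By Lemma 2.3(i) at level $n+1$, the first $a$ sides contribute $(1+o(1))a$. So the last side $[z',z]$ contributes at least $a/2$ in modulus. By (12), it contributes at most $(3+o(1))\delta_n(z)/\delta_{n+1}(z)$. Hence $a\,\delta_{n+1}(z)\le7\delta_n(z)$. Using (12) again, we obtain by induction on $i$ that
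$$|G^i(z)-z|\le8\delta_n(z)\qquad(0\le i\le a).$$

Every $0\le k<q_{n+2}$ can be written as $k=j+iq_{n+1}$, with $0\le j<q_{n+1}$ and $0\le i\le a$. By Lemma 2.3(ii) and (5),
$$|f^k(z)-f^j(z)|\le9\delta_n(f^j(z))\le9C_K(5/6)^n|f^j(z)| .$$
So the positive numbers $\rho_n=\min_{0\le k<q_n}|f^k(z)|$ satisfy $\rho_{n+2}\ge(1-9C_K(5/6)^n)\rho_{n+1}$ for large $n$. They are therefore bounded away from $0$, as required. $\diamondsuit$

**Proof of Corollary.** Passing to an iterate and changing coordinate, assume that $0$ is a Cremer fixed point. Let $K$ be a hedgehog at $0$, and let $z\in K$. By (5) and (a), $f^{q_n}\to\mathrm{id}$ and $(f^{q_n})'\to1$ on $K$.

If $z$ lay in the Fatou set, its component would thus be a rotation domain. The orbit of $z$ would then stay away from $0$, contrary to Lemma 2.4. So $z$ lies in the Julia set.

Suppose that a small disc $D$ around $z$ missed the post-critical set. The branch of $f^{-q_n}$ sending $f^{q_n}(z)$ to $z$ would be univalent on $D$. By the one-quarter theorem, its image would contain a fixed disc around $z$. That disc would be mapped into $D$ by $f^{q_n}$ for all large $n$, which is impossible at a point of the Julia set.

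So $K$ lies in both sets, and the Main Theorem applies. $\diamondsuit$

## 3. Remarks.

1. The finite type hypothesis enters only through Proposition 2.7. The examples of [B1] and [B2] show that it cannot be dropped from either part of the Main Theorem. For both families of examples, the conclusion of that proposition must therefore fail.

2. The proof of part (2) shows that (11) fails at every point $z\neq0$ of a non-linearisable $K$, for some $R$ and infinitely many $n$. By Lemma 2.8, $K$ is porous along a sequence of scales at each such point.

3. By part (2), the factor $A^{\log^*(1/s)}$ in part (1) cannot be replaced by a constant. We do not claim that it is optimal for a given rotation number.
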